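# Stationary Navier–Stokes flows with arbitrary fluxes in plane exterior domains

Claude

*Autonomous unpublished manuscript*

We consider the stationary Navier–Stokes equations in the exterior $\Omega\subset\mathbb R^2$ of finitely many obstacles, with the viscosity normalised to one:

$$-\Delta u+(u\cdot\nabla)u+\nabla p=f,\qquad \operatorname{div}u=0\quad\text{in }\Omega,\qquad u=a\quad\text{on }\partial\Omega. \tag{1}$$

Since Leray's memoir of 1933 [14], one looks for solutions whose dissipation $\int_\Omega|\nabla u|^2$ is finite. Such solutions are known to exist when the total flux of $a$ vanishes, when the fluxes are small, or when the problem has a mirror symmetry. We prove that they exist for **every** boundary datum, and we bound their dissipation explicitly.

Our approximation resembles a device from Jarrín's thesis [8]. To control the energy balance on an unbounded domain, he adds a linear damping term whose coefficient is tuned to an artificial length. Our damping is concentrated on a circle of radius $R$. For one value of the coefficient, the Bernoulli pressure on this circle is bounded from above and from below by its values near the obstacles. This leads to a bound on the dissipation that does not depend on $R$.

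Section 1 describes the problem, the earlier work and the results. Section 2 introduces the damped equations, and Section 3 estimates their dissipation. In Section 4 we remove the damping. Three technical lemmas are proved in Section 5.

## 1. Introduction

### 1.1 The flux problem in an exterior domain

Let $\Omega=\mathbb R^2\setminus\bigcup_{j=1}^N\overline{O_j}$, where $N\ge1$ and the $O_j$ are bounded, simply connected Lipschitz domains with disjoint closures. Let $\Gamma_j=\partial O_j$, and let $n$ be the unit normal pointing into the fluid. We write $B_r$ for the disc of radius $r$ about the origin, $S_r=\partial B_r$ and $\Omega_r=\Omega\cap B_r$.

We fix $\rho$ so that $B_\rho$ contains the closed obstacles. The data are $a\in H^{1/2}(\partial\Omega)$ and a force $f\in L^2(\Omega)$ vanishing outside $B_\rho$. We set

$$\mathcal F_j=\int_{\Gamma_j}a\cdot n,\qquad \mathcal F=\sum_j\mathcal F_j,\qquad F=\sum_j|\mathcal F_j|,\qquad A=1+\|a\|_{H^{1/2}}+\|f\|_{L^2}.$$

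The constants $C,C_1,\dots$ depend only on $\Omega$ and $\rho$.

**Definition 1.1 (D-solution).** A D-solution is a field $u$ with $u\in H^1(\Omega_r)$ for all $r\geq\rho$ and $\nabla u\in L^2(\Omega)$, which has trace $a$ and satisfies the equations (1) in the sense of distributions for some pressure $p$.

The question is the following.

> Does (1) have a D-solution whatever the fluxes $\mathcal F_1,\dots,\mathcal F_N$?

By solving the divergence equation in $\Omega_\rho$ (see [2, Chapter III]), one obtains a divergence-free field $b$, linear in $a$, such that

$$b=a\ \text{ on }\partial\Omega,\qquad b=\frac{\mathcal F\,x}{2\pi|x|^2}\ \text{ for }|x|\ge\rho,\qquad \|b\|_{H^1(\Omega_{2\rho})}+\|\nabla b\|_{L^2(\Omega)}\le CA. \tag{2}$$

In polar coordinates, the energy identity for $w=u-b$ contains the term

$$\frac{\mathcal F}{2\pi}\int_{|x|>\rho}\frac{w_\theta^2-w_r^2}{|x|^2}\,dx .$$

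This term has no sign and scales exactly like $\int|\nabla w|^2$. For large $\mathcal F$ it cannot be absorbed. It may also be carried by arbitrarily large scales, where local compactness arguments do not see it.

### 1.2 Known results

**A) Bounded domains.** Here $\mathcal F=0$ is necessary. When every $\mathcal F_j$ vanishes, existence is due to Leray [14], and Hopf's cut-off [7] gives an explicit bound. The general case was settled by Korobkov, Pileckas and Russo [10] for $C^2$ domains. Their proof is by contradiction and studies the level lines of the Bernoulli pressure of a limiting Euler flow.

**B) Exterior domains.** Leray [14] constructed D-solutions when every $\mathcal F_j$ vanishes, and A. Russo [17] allowed small fluxes. For general domains and large data, the best result we know is that of Korobkov, Pileckas and Russo [12]: a D-solution exists if $\partial\Omega$ is $C^2$, $f=0$ and $\mathcal F=0$.

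A large total flux has been treated under a mirror symmetry [9], and near explicit radial flows outside a disc [5]. With two axes of symmetry, Pileckas and R. Russo [16] obtained solutions that vanish at infinity. To our knowledge the general case has remained open. The survey [13] describes the subject.

**C) Behaviour at infinity.** We quote the following theorem. It is used only in Corollary 1.4.

**Theorem 1.2 (Korobkov–Pileckas–Russo [11]).** *A solution of the unforced stationary Navier–Stokes equations outside a disc, with $\nabla u\in L^2$, converges uniformly to a constant vector at infinity.*

### 1.3 The results

**Theorem 1.3 (Existence for arbitrary fluxes).** *For every $a\in H^{1/2}(\partial\Omega)$ and every $f\in L^2(\Omega)$ vanishing outside $B_\rho$, problem (1) has a D-solution such that*

$$\|\nabla u\|_{L^2(\Omega)}\le\exp\big(CA\,e^{CF}\big). \tag{3}$$

As in [9, 12, 14], the limit at infinity is not prescribed. A rotational symmetry is enough to identify it.

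**Corollary 1.4.** *Let $Q$ be the rotation by $2\pi/m$, where $m\ge2$ is an integer. Suppose that $Q\Omega=\Omega$, $a(Qx)=Qa(x)$ and $f(Qx)=Qf(x)$. Then, for arbitrary fluxes, (1) has a D-solution that tends to zero uniformly at infinity.*

The proof does not rely on the existence theorem of [10]. It gives a quantitative version of that theorem, valid for Lipschitz boundaries.

**Theorem 1.5 (Bounded domains).** *Let $\Omega\subset\mathbb R^2$ be a bounded Lipschitz domain with boundary components $\Gamma_1,\dots,\Gamma_N$. Let $a\in H^{1/2}(\partial\Omega)$ satisfy $\mathcal F=0$, and let $f\in L^2(\Omega)$. Then (1) has a solution in $H^1(\Omega)$, and every such solution satisfies (3) with $C=C(\Omega)$.*

## 2. The damped Navier–Stokes equations

### 2.1 Description of the model

In [8, Chapters 1–2], a term $-\alpha u$ makes up for the missing Poincaré inequality in the whole space. Its coefficient is fixed as $\alpha=\nu/L^2$, where $\nu$ is the viscosity and $L$ is a length introduced by hand. The dissipation is bounded through the energy balance, and stationary solutions are obtained from Schaefer's theorem.

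Our model also involves a length $R>2\rho$. However, a damping spread over the fluid absorbs vorticity, and our argument needs the vorticity flux to be divergence-free. We therefore place all the damping on $S_R$. The flux $\mathcal F$ crosses this circle uniformly, and the fluid slides along it subject to friction. Let

$$V_R=\{\varphi\in H^1(\Omega_R):\ \operatorname{div}\varphi=0,\ \ \varphi=0\text{ on }\partial\Omega,\ \ \varphi\cdot x=0\text{ on }S_R\}.$$

The damped problem is to find $u\in b+V_R$ such that

$$\int_{\Omega_R}\nabla u:\nabla\varphi+\alpha\int_{S_R}u\cdot\varphi+\int_{\Omega_R}(u\cdot\nabla)u\cdot\varphi=\int_{\Omega_R}f\cdot\varphi\qquad\text{for all }\varphi\in V_R. \tag{4}$$

### 2.2 The damping parameter

We write $v^\perp=(-v_2,v_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\omega=\operatorname{curl}u=\partial_1u_2-\partial_2u_1$.

The natural boundary condition in (4) is $\partial_ru_\theta+\alpha u_\theta=0$. Since $u_r$ is constant on $S_R$, it reads $\omega=(1/R-\alpha)u_\theta$. From now on we take

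$$\alpha=1/R.$$

The total mass of the damping is then of order one, as it is for the density $1/R^2$ on $B_R$. With this value we obtain $\omega=0$ on $S_R$, the free boundary condition of J.-L. Lions [15]. The next two lemmas make this precise and are proved in Section 5.

**Lemma 2.1.** *If $\varphi\in V_R$, and $v\in V_R$ or $v\in b+V_R$, then*

$$\int_{\Omega_R}\nabla v:\nabla\varphi+\frac1R\int_{S_R}v\cdot\varphi=\int_{\Omega_R}\operatorname{curl}v\,\operatorname{curl}\varphi .$$

In particular $\|\nabla w\|_{L^2}\le\|\operatorname{curl}w\|_{L^2}$ on $V_R$, and $\|\operatorname{curl}w\|_{L^2}$ is a Hilbert norm on this space. Since $(u\cdot\nabla)u=\omega u^\perp+\nabla|u|^2/2$, problem (4) becomes

$$\int_{\Omega_R}\omega\operatorname{curl}\varphi+\int_{\Omega_R}\omega\,u^\perp\cdot\varphi=\int_{\Omega_R}f\cdot\varphi\qquad\text{for all }\varphi\in V_R. \tag{5}$$

**Lemma 2.2.** *Let $u\in b+V_R$ solve (5). There is $\Phi\in L^2(\Omega_R)$ such that*

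$$\nabla\Phi=\nabla^\perp\omega-\omega\,u^\perp+f. \tag{6}$$

*We have $u\in H^2_{loc}(\Omega_R)$ and $\omega,\Phi\in H^1_{loc}(\Omega_R)$. All three are smooth on $\{\rho<|x|\le R\}$, and $\omega=0$ on $S_R$.*

### 2.3 A property of the Bernoulli pressure

The function $\Phi=p+|u|^2/2$ is the Bernoulli pressure. Where $f=0$ it obeys a one-sided maximum principle, which has been a basic tool since Gilbarg and Weinberger [4]. Our choice of damping gives a two-sided statement on $S_R$. This is the main new point of the proof.

**Proposition 2.3.** *Let $u\in b+V_R$ solve (5). Then $\Phi(S_R)\subset\Phi(S_r)$ for every $r\in(\rho,R)$.*

**Proof.** Suppose that $x_0\in S_R$ and that $c=\Phi(x_0)$ is not in $\Phi(S_r)$. Choose a smooth function $g\ge0$ that vanishes on $\Phi(S_r)$ and satisfies $g(c)>0$.

In the annulus $\mathcal A=\{r<|x|<R\}$ we have $f=0$, so (6) gives

$$\nabla\omega-\omega u=-\nabla^\perp\Phi .$$

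Hence the field $g(\Phi)(\nabla\omega-\omega u)$ is divergence-free, and it vanishes on $S_r$. For $\kappa>0$ we integrate it against the gradient of $\omega/(\kappa+|\omega|)$, a function that vanishes on $S_R$. This yields

$$\int_{\mathcal A}g(\Phi)\frac{|\nabla\omega|^2}{(\kappa+|\omega|)^2}=\int_{\mathcal A}g(\Phi)\frac{\omega\,u\cdot\nabla\omega}{(\kappa+|\omega|)^2}.$$

Set $\ell_\kappa=\log(1+|\omega|/\kappa)$, as in the proof of the weak maximum principle in [3, Chapter 8]. The Cauchy–Schwarz inequality gives

$$\int_{\mathcal A}g(\Phi)|\nabla\ell_\kappa|^2\le\int_{\mathcal A}g(\Phi)|u|^2, \tag{7}$$

and the right-hand side does not depend on $\kappa$.

Let $x\in\overline{\mathcal A}$ satisfy $\Phi(x)=c$, so that $x\notin S_r$. Let $U\subset\mathcal A$ be the intersection of $B_R$ with a disc about $x$, so small that $g(\Phi)\ge g(c)/2$ on $U$. Suppose that $x\in S_R$, or that $\omega$ vanishes on a nonempty open subset of $U$. In either case, (7) and the Poincaré inequality bound $\ell_\kappa$ in $L^2(U)$ uniformly in $\kappa$. Letting $\kappa\to0$ gives $\omega=0$ on $U$, and then $\Phi=c$ on $U$ by (6).

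Now let $Z$ be the interior of $\{x\in\mathcal A:\omega=0,\ \Phi=c\}$. The first case, applied at $x_0$, shows that $Z$ is nonempty. The second shows that $Z$ is relatively closed in $\mathcal A$. So $Z=\mathcal A$, and by continuity $\Phi=c$ on $S_r$. This is a contradiction. ∎

## 3. Some estimates on the energy dissipation

Throughout this section $u=b+w$, with $w\in V_R$, solves (5). We put

$$J=A+\|\operatorname{curl}w\|_{L^2(\Omega_R)}.$$

By (2), Lemma 2.1 and the Poincaré inequality in $\Omega_{2\rho}$,

$$\|\nabla u\|_{L^2(\Omega_R)}+\|u\|_{H^1(\Omega_{2\rho})}+\|w\|_{H^1(\Omega_{2\rho})}\le CJ. \tag{8}$$

The dissipation, of order $J^2$, is essentially a sum of fluxes multiplied by differences of Bernoulli pressure. We shall show that these differences are much smaller than $J^2$ when $J$ is large.

### 3.1 Near the obstacles

A Lipschitz domain has a collar of the following form (see [6, Section 4]). There are a smooth field $X$ and a number $\delta_0\in(0,1/2)$ such that $(y,t)\mapsto y+tX(y)$ is bi-Lipschitz from $\partial\Omega\times[0,\delta_0]$ onto a neighbourhood of $\partial\Omega$ in $\overline\Omega\cap B_\rho$. We regard $t$ as a function on this collar, and write $\Gamma_j^t$ for the image of $\Gamma_j\times\{t\}$.

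Let $0<\delta\le\delta_0/2$ be a parameter to be chosen later. Set

$$L=\log\frac1\delta,\qquad \varepsilon=C_1\Big(\frac{AJ^2}{L}+\delta^{-4}A^2J^{5/3}\Big), \tag{9}$$

where $C_1\ge1$ is large enough for the next lemma. Note that $\varepsilon\ge AJ\ge A^2\ge1$.

**Lemma 3.1.** *For each $j$ there is a curve $\gamma_j=\Gamma_j^{t_j}$, with $t_j\in(\delta^2,\delta)$, that has the following properties.*

1. *The trace of $\Phi$ on $\gamma_j$ is continuous, and its range $I_j$ is an interval of length at most $\varepsilon$.*

2. *Let $\Lambda_j$ be the region between $\Gamma_j$ and $\gamma_j$, and let $n$ be the normal to $\gamma_j$ pointing out of $\Lambda_j$. Fix $p_j\in I_j$ and define*
$$e_j=\int_{\gamma_j}\big[(\Phi-p_j)\,u\cdot n+\omega\,u^\perp\cdot n\big].$$
*Then $\big|e_j+\int_{\Lambda_j}\omega^2\big|\le\varepsilon$. In particular $e_j\le\varepsilon$.*

The proof is in Section 5. The first point is a quantitative form of a known fact: the pressure of a limiting Euler flow is constant on each boundary component (see Amick [1]). The logarithmic gain comes from Hardy's inequality, as in [7].

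### 3.2 Between the obstacles and the circle

Let $D=\Omega_R\setminus\bigcup_j\overline{\Lambda_j}$, and let $\langle\cdot\rangle$ denote the average over $S_R$.

**Proposition 3.2 (Energy balance by levels).** *Let $g$ be bounded, continuous and piecewise affine with finitely many corners, and suppose that it is constant on each $I_j$. Let $G'=g$. Then*

$$\int_Dg'(\Phi)\nabla\Phi\cdot(\nabla\Phi-f)+\int_Dg(\Phi)(\omega^2-f\cdot u)=\sum_j\big[g(p_j)e_j+\mathcal F_jG(p_j)\big]-\mathcal F\,\langle G(\Phi)\rangle. \tag{10}$$

**Proof.** By Lemma 2.2, $\omega,\Phi\in H^1(D)$ and $u\in H^2(D)$. The function $h=g(\Phi)$ is constant on each $\gamma_j$. We extend it by these constants to an element of $H^1(B_R)$, and we extend $\omega|_D$ to an element of $H^1_0(B_R)$. Then

$$\int_D\nabla h\cdot\nabla^\perp\omega=\int_{B_R}\nabla h\cdot\nabla^\perp\omega=0.$$

We now use (6), the identity $\operatorname{div}u^\perp=-\omega$, and the vanishing of $\omega$ on $S_R$:

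$$\int_D\nabla h\cdot(\nabla\Phi-f)=-\int_D\omega\,u^\perp\cdot\nabla h=\int_Dh\,(u^\perp\cdot\nabla\omega-\omega^2)+\sum_jg(p_j)\int_{\gamma_j}\omega\,u^\perp\cdot n .$$

The scalar product of (6) with $u$ gives $u^\perp\cdot\nabla\omega=f\cdot u-u\cdot\nabla\Phi$. It remains to compute $\int_Dh\,u\cdot\nabla\Phi=\int_D\operatorname{div}(G(\Phi)u)$.

On $\gamma_j$ we have $G(\Phi)=G(p_j)+g(p_j)(\Phi-p_j)$, and $\int_{\gamma_j}u\cdot n=\mathcal F_j$. On $S_R$ we have $u_r=\mathcal F/(2\pi R)$. Therefore

$$\int_Dh\,u\cdot\nabla\Phi=\mathcal F\,\langle G(\Phi)\rangle-\sum_j\Big[\mathcal F_jG(p_j)+g(p_j)\int_{\gamma_j}(\Phi-p_j)\,u\cdot n\Big].$$

Combining these identities gives (10). ∎

The next proof uses dyadic bands of levels below the largest boundary value of $\Phi$, an idea taken from [10]. Proposition 2.3 allows us to run the argument in the fixed domain $\Omega_{2\rho}$, so that no constant depends on $R$.

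**Proposition 3.3 (Pressure differences).** *Let $M$ be the maximum of $\Phi$ on $S_R\cup\gamma_1\cup\dots\cup\gamma_N$. On this set,*

$$M-Ce^{CF}\varepsilon\le\Phi\le M .$$

**Proof.** *Step 1: one band.* For $k\ge1$ let

$$T_k=\big[M-2^{k+1}N\varepsilon,\ M-2^kN\varepsilon\big]\setminus\bigcup_jI_j .$$

By Lemma 3.1, $|T_k|\ge2^{k-1}N\varepsilon\ge1$. Define

$$g_k(s)=\frac{|T_k\cap(-\infty,s)|}{|T_k|},\qquad G_k(s)=\int_{-\infty}^sg_k .$$

The function $g_k$ is admissible in Proposition 3.2. It satisfies $0\le g_k\le1$ and $0\le g_k'\le|T_k|^{-1}\le1$. Moreover $0\le G_k\le2^{k+1}N\varepsilon$ on $(-\infty,M]$.

In (10) we drop the nonnegative term $\int_Dg_k(\Phi)\omega^2$. We use the inequality $\nabla\Phi\cdot(\nabla\Phi-f)\ge\frac12|\nabla\Phi|^2-\frac12|f|^2$ and the bounds

$$e_j\le\varepsilon,\qquad \|f\|_{L^2}^2\le\varepsilon,\qquad \int|f||u|\le CAJ\le C\varepsilon.$$

We obtain

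$$\int_Dg_k'(\Phi)|\nabla\Phi|^2\le C(1+F)\,2^k\varepsilon .$$

Multiplying by $|T_k|^{-1}$, we find

$$\int_D|\nabla g_k(\Phi)|^2\le C(1+F). \tag{11}$$

*Step 2: adding the bands.* Let $\Theta=\sum_{k=1}^Kg_k(\Phi)$, where $K$ is an integer to be chosen. This function is constant on each $\gamma_j$, and we extend it by that constant to $\Lambda_j$. The sets $T_k$ overlap at most at endpoints, so the gradients of the terms are orthogonal in $L^2$. By (11),

$$\|\nabla\Theta\|_{L^2(\Omega_R)}^2\le CK(1+F).$$

Let $\bar\Theta$ be the mean of $\Theta$ on $\Omega_{2\rho}$. Then $\|\Theta-\bar\Theta\|_{H^1(\Omega_{2\rho})}\le C\|\nabla\Theta\|_{L^2}$. The trace inequality on $\Gamma_j$ gives

$$|\Theta-\bar\Theta|\le C\|\nabla\Theta\|_{L^2}\quad\text{on }\gamma_j.$$

By Fubini's theorem and the embedding $H^1(S_r)\subset L^\infty(S_r)$, the same bound holds on $S_r$ for some $r\in(\rho,2\rho)$. Thus the oscillation of $\Theta$ on the set

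$$\Sigma=S_r\cup\gamma_1\cup\dots\cup\gamma_N$$

is at most $C_2\sqrt{K(1+F)}$. We take for $K$ the least integer greater than $C_2^2(1+F)$. The oscillation is then smaller than $K$.

*Step 3: conclusion.* By Proposition 2.3, $\Phi$ takes the value $M$ at some point of $\Sigma$, and $\Theta=K$ at that point. Hence $\Theta>0$ on all of $\Sigma$. This implies

$$\Phi>M-2^{K+1}N\varepsilon\quad\text{on }\Sigma.$$

By Proposition 2.3 again, the same inequality holds on $S_R$. Finally, $2^{K+1}N\le Ce^{CF}$. ∎

### 3.3 The bound on the dissipation

**Theorem 3.4.** *For every $R>2\rho$, every solution $u\in b+V_R$ of (5) satisfies*

$$\|\nabla u\|_{L^2(\Omega_R)}\le\exp\big(CAe^{CF}\big).$$

**Proof.** Take $g=1$ and $G(s)=s-M$ in (10), and add $\sum_j\int_{\Lambda_j}\omega^2$ to both sides:

$$\int_{\Omega_R}\omega^2=\int_Df\cdot u+\sum_j\Big(e_j+\int_{\Lambda_j}\omega^2\Big)+\sum_j\mathcal F_j(p_j-M)-\mathcal F\,\langle\Phi-M\rangle .$$

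By Lemma 3.1 and Proposition 3.3, the right-hand side is at most $Ce^{CF}\varepsilon$. Since $J^2\le C(A^2+\|\omega\|_{L^2}^2)$, the definition (9) gives

$$J^2\le C_3e^{C_3F}\Big(\frac{AJ^2}{L}+e^{4L}A^2J^{5/3}\Big).$$

The constant $C_3$ does not depend on $\delta$, and we may assume that $C_3\ge\log(2/\delta_0)$. We can therefore choose

$$L=2C_3A\,e^{C_3F},\qquad \delta=e^{-L}.$$

The first term on the right is then $J^2/2$. Absorbing it, we get $J^{1/3}\le ALe^{4L}\le e^{6L}$. The theorem follows from (8). ∎

## 4. Existence

### 4.1 Removing the damping

**Proof of Theorem 1.3.** We first solve (5) for fixed $R$. By the Riesz representation theorem there is a unique $u_0\in b+V_R$ such that

$$\int_{\Omega_R}\operatorname{curl}u_0\operatorname{curl}\varphi=\int_{\Omega_R} f\cdot\varphi\qquad\text{for all }\varphi\in V_R.$$

Define $\mathcal T:V_R\to V_R$ by

$$\int_{\Omega_R}\operatorname{curl}(\mathcal Tz)\operatorname{curl}\varphi=-\int_{\Omega_R}\operatorname{curl}(u_0+z)\,(u_0+z)^\perp\cdot\varphi\qquad\text{for all }\varphi\in V_R .$$

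The map $z\mapsto\operatorname{curl}(u_0+z)(u_0+z)^\perp$ from $V_R$ to $L^{4/3}$ is continuous, and it is bounded on bounded sets. The embedding $V_R\subset L^4$ is compact. Hence $\mathcal T$ is continuous and compact. By Schaefer's theorem [3, Theorem 11.3], it has a fixed point provided that the solutions of $z=s\mathcal Tz$, for $s\in[0,1]$, form a bounded set.

Let $z$ be such a solution, and set $u=u_0+z$ and $\omega=\operatorname{curl}u$. Then $su\in sb+V_R$ solves (5) with the data $(sa,sf)$. Theorem 3.4 therefore bounds $\|s\omega\|_{L^2}$ independently of $s$. Since $z^\perp\cdot z=0$,

$$\|\operatorname{curl}z\|_{L^2}^2=-s\int_{\Omega_R}\omega\,u_0^\perp\cdot z\le\|s\omega\|_{L^2}\|u_0\|_{L^4}\|z\|_{L^4}.$$

This bounds $z$ in $V_R$. So (5) has a solution $u_R$.

By Theorem 3.4 and the Poincaré inequality for $u_R-b$, the fields $u_R$ are bounded in $H^1(\Omega_r)$ for each fixed $r$. Along a sequence $R\to\infty$ they converge to a field $u$, weakly in every $H^1(\Omega_r)$ and strongly in every $L^4(\Omega_r)$. The limit is divergence-free, has trace $a$ and satisfies (3).

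For a divergence-free $\varphi\in C_c^\infty(\Omega)$, the damping term in (4) vanishes once $R$ is large, and the other terms pass to the limit. De Rham's theorem supplies the pressure. ∎

**Proof of Corollary 1.4.** Averaging over the powers of $Q$, we may assume that $b(Qx)=Qb(x)$. Then $u_0$ has the same symmetry by uniqueness, and $\mathcal T$ preserves the closed subspace of symmetric fields in $V_R$. Applying Schaefer's theorem in that subspace and passing to the limit, we obtain a symmetric D-solution. By Theorem 1.2 it has a uniform limit $u_\infty$ at infinity. The symmetry gives $Qu_\infty=u_\infty$, so $u_\infty=0$. ∎

**Proof of Theorem 1.5.** Since $\mathcal F=0$, the datum has a divergence-free extension $b$, linear in $a$, with $\|b\|_{H^1(\Omega)}\le CA$. Replace $\Omega_R$ and $\Omega_{2\rho}$ by $\Omega$, and replace $V_R$ by the divergence-free subspace of $H_0^1(\Omega)$. Then (5) is the weak form of (1).

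The interior part of Lemma 2.2, the bound (8) and Lemma 3.1 hold with the same proofs. Identity (10) holds without its last term. In its proof, we extend $h$ by constants to $\mathbb R^2$, and $\omega|_D$ to a compactly supported $H^1$ function.

In Proposition 3.3 we omit both circles and take $\Sigma=\bigcup_j\gamma_j$, so Proposition 2.3 is not needed. The proof of Theorem 3.4 then gives (3) for every solution. The fixed point argument above gives existence. ∎

### 4.2 Conclusions

No condition on the fluxes is needed for the existence of a plane exterior flow with finite dissipation. The argument does not allow us to prescribe the velocity at infinity for general data, which is a separate problem. It also uses two dimensions twice: in Proposition 2.3, where $\Phi$ is a stream function for the vorticity flux, and in Lemma 3.1, where an integrable gradient controls the oscillation on a curve. We do not claim that the bound (3) is sharp.

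## 5. Proofs of the technical lemmas

### Proof of Lemma 2.1

We have the pointwise identity

$$\nabla v:\nabla\varphi-\operatorname{curl}v\operatorname{curl}\varphi=\partial_iv_j\,\partial_j\varphi_i.$$

For smooth fields with $\varphi=0$ near $\partial\Omega$, the divergence theorem applied to $(\varphi\cdot\nabla)v-\varphi\operatorname{div}v$ gives

$$\int_{\Omega_R}\big(\partial_iv_j\,\partial_j\varphi_i-\operatorname{div}v\operatorname{div}\varphi\big)=\frac1R\int_{S_R}\big[\varphi_\theta(\partial_\theta v_r-v_\theta)-\varphi_r(v_r+\partial_\theta v_\theta)\big].$$

Only tangential derivatives appear on the right. By density, the formula extends to $H^1$ fields with $\varphi=0$ on $\partial\Omega$, the boundary terms being read as pairings between $H^{1/2}$ and $H^{-1/2}$.

In our case both fields are divergence-free. On $S_R$ we have $\varphi_r=0$, and $v_r$ is constant. The right-hand side is therefore $-R^{-1}\int_{S_R}v\cdot\varphi$. ∎

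### Proof of Lemma 2.2

Since $\omega u\in L^{4/3}(\Omega_R)$, the right-hand side of (6) belongs to $H^{-1}(\Omega_R)$. By (5) it annihilates the divergence-free fields of $H_0^1(\Omega_R)$. It is therefore the gradient of some $\Phi\in L^2(\Omega_R)$. Taking the curl of (6), we get

$$\Delta\omega=\operatorname{div}(\omega u+f^\perp). \tag{12}$$

Interior regularity gives $\omega\in W^{1,4/3}_{loc}\subset L^4_{loc}$. Then $\omega u\in L^2_{loc}$, so $\omega\in H^1_{loc}$. From $\Delta u=\nabla^\perp\omega$ and (6) we deduce that $u\in H^2_{loc}$ and $\Phi\in H^1_{loc}$.

Now let $\xi$ be smooth on $\overline{B_R}$, and suppose that it vanishes on $S_R$ and near $\overline{B_\rho}$. Then $\nabla^\perp\xi\in V_R$, and (5) gives

$$\int\omega\,(\Delta\xi+u\cdot\nabla\xi)=0.$$

Let $\chi$ be a smooth radial cut-off that vanishes near $\overline{B_\rho}$ and equals one near $S_R$. The last identity shows that $\chi\omega\in L^2(B_R)$ is a very weak solution of a Poisson equation with zero Dirichlet data and right-hand side in $W^{-1,4/3}(B_R)$. Such solutions are unique, so $\chi\omega\in W_0^{1,4/3}(B_R)$. In particular $\omega=0$ on $S_R$.

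In the annulus $\rho<|x|<R$, the field $u-b$ has zero flux and $\operatorname{curl}b=0$. Hence $u-b=\nabla^\perp\psi$, where $\Delta\psi=\omega$ and $\psi=0$ on $S_R$. Applying elliptic regularity alternately to the Dirichlet problems for $\psi$ and $\omega$ gives smoothness on $\{\rho<|x|\le R\}$. The smoothness of $\Phi$ follows from (6). ∎

### Proof of Lemma 3.1

On the collar, Lebesgue measure is comparable to the product of $dt$ and arc length on the curves $\Gamma_j^t$. The trace inequality from $H^1$ to $L^2(\Gamma_j^t)$ holds uniformly in $t$. Since $w=0$ on $\partial\Omega$, the one-dimensional Hardy inequality gives $\|w/t\|_{L^2}\le CJ$ on the collar.

*Step 1: a local estimate for the vorticity.* Let $\chi$ be a Lipschitz cut-off that equals one for $\delta^2\le t\le\delta$, is supported in $\delta^2/2\le t\le2\delta$, and satisfies $0\le\chi\le1$ and $|\nabla\chi|\le C\delta^{-2}$. Put $Y=\|\nabla(\chi\omega)\|_{L^2}$. Testing (12) with $\chi^2\omega$ gives

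$$Y^2=\int\omega^2|\nabla\chi|^2+\int\chi\,\omega^2\,u\cdot\nabla\chi+\int f^\perp\cdot\nabla(\chi^2\omega).$$

Ladyzhenskaya's inequality gives $\|\chi\omega\|_{L^4}\le CJ^{1/2}Y^{1/2}$. We estimate the middle term by Hölder's inequality, with $\chi\omega$ and $u$ in $L^4$ and $\omega$ in $L^2$. Using (8), we obtain

$$Y^2\le C\delta^{-4}J^2+C\delta^{-2}J^{5/2}Y^{1/2}+JY .$$

Since $J\ge1$, it follows that

$$\|\chi\omega\|_{H^1}\le C\delta^{-2}J^{5/3}. \tag{13}$$

*Step 2: choice of the curve.* By (6),

$$|\nabla\Phi|\le|\omega||w|+|\omega||b|+|\nabla\omega|+|f|.$$

We divide by $t$ and integrate over $\{\delta^2<t<\delta\}$. For the first term we use Hardy's inequality. For the others we use $1/t\le\delta^{-2}$ together with (2), (8) and (13). This gives

$$\int_{\delta^2}^{\delta}\Big(\int_{\Gamma_j^t}|\nabla\Phi|\Big)\frac{dt}{t}\le CJ^2+C\delta^{-4}AJ^{5/3}.$$

For almost every $t$, the trace of $\Phi$ on $\Gamma_j^t$ is absolutely continuous, and its oscillation is at most $\int_{\Gamma_j^t}|\nabla\Phi|$. Since $\int_{\delta^2}^\delta dt/t=L\ge1$, we can choose $t_j$ so that

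$$|I_j|\le \frac{CJ^2}{L}+C\delta^{-4}AJ^{5/3}. \tag{14}$$

This proves the first point.

*Step 3: the energy balance in the layer.* We multiply (6) by $w$ and integrate over $\Lambda_j$. To justify this, split $w$ with a cut-off into two parts. One lies in $H_0^1(\Lambda_j)$. The other is supported away from $\Gamma_j$, where $\omega$ and $\Phi$ are in $H^1$. Since $\int_{\gamma_j}w\cdot n=0$, we obtain

$$\int_{\Lambda_j}\big(\omega\operatorname{curl}w+\omega\,u^\perp\cdot w-f\cdot w\big)+\int_{\gamma_j}\big[(\Phi-p_j)\,w\cdot n+\omega\,w^\perp\cdot n\big]=0 .$$

We substitute $w=u-b$ and use $u^\perp\cdot u=0$:

$$e_j+\int_{\Lambda_j}\omega^2=\int_{\Lambda_j}\big(\omega\operatorname{curl}b+f\cdot w+\omega\,u^\perp\cdot b\big)+\int_{\gamma_j}\big[(\Phi-p_j)\,b\cdot n+\omega\,b^\perp\cdot n\big].$$

The first two terms on the right are at most $CAJ$ in absolute value. The third is at most

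$$\|\omega\|_{L^2}\|u\|_{L^6(\Lambda_j)}\|b\|_{L^6(\Lambda_j)}|\Lambda_j|^{1/6}\le CAJ^2\delta^{1/6}\le \frac{CAJ^2}{L} .$$

By the trace inequality, the two boundary terms are at most $CA|I_j|$ and $CA\|\chi\omega\|_{H^1}$. In view of (13) and (14), the total is at most $\varepsilon$ when $C_1$ is large enough. ∎

---

**Keywords:** Navier–Stokes equations; stationary system; exterior domain; Leray's flux problem; damping.

**Abstract.** We prove that the stationary Navier–Stokes equations in a plane exterior Lipschitz domain have a solution with finite Dirichlet integral for every boundary datum in $H^{1/2}$ and every square-integrable force with bounded support. No symmetry, smallness or flux condition is assumed, and the Dirichlet integral is bounded explicitly in terms of the data. The solution is a limit of flows damped on a large circle, with the damping coefficient chosen so that the Bernoulli pressure on that circle is controlled from both sides. For data invariant under a nontrivial finite rotation group, the solution can be chosen to vanish at infinity. The proof also gives an explicit a priori bound for Leray's problem in bounded plane Lipschitz domains.
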